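# Failure of partial regularity for geodesics in the space of Kähler metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chu, Tosatti and Weinkove proved that any two Kähler potentials are joined by a $C^{1,1}$ geodesic. We show that in complex dimension at least two this cannot be improved by discarding a small singular set. There are real-analytic endpoints whose geodesic is, at every interior time, nowhere $C^2$ on an open set carrying nearly all the volume. On every compact Kähler surface there are arbitrarily close smooth endpoints whose geodesic is nowhere smooth, and partial regularity fails even for generic endpoints.

## 1. Introduction

Let $(X,\omega)$ be a compact Kähler manifold of dimension $n$. Put $dd^c=i\partial\bar\partial$ and $\mathcal H=\{\psi\in C^\infty(X):\omega+dd^c\psi>0\}$. Following Semmes [Se] and Donaldson [Do], the *geodesic* joining $\varphi_0,\varphi_1\in\mathcal H$ is the bounded $\omega$-plurisubharmonic function $\varphi(x,t+is)=\varphi_t(x)$, $0\le t\le1$, that has these boundary values and solves
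$$(\omega+dd^c\varphi)^{n+1}=0 .$$
Write $\omega_t=\omega+dd^c\varphi_t$ and $\mathrm{vol}_t=\omega_t^n/\int_X\omega^n$.

### Previous results

Donaldson conjectured that geodesics are smooth. Chen [Ch] bounded their Laplacian, and Chu–Tosatti–Weinkove [CTW] proved that $\varphi\in C^{1,1}(X\times[0,1])$. By work of Lempert–Vivas [LV] and Darvas–Lempert [DL], $\varphi$ need not be $C^2$ on all of $X\times[0,1]$. Sufficiently close endpoints give any prescribed finite regularity [CFH], but not always smoothness [Hu].

Recently Xiao–Yao [XY] showed that $\omega_t$ can degenerate on an open set, and Guo–Sheng [GS] that it can have isolated zeros. In both constructions the geodesic is smooth near the degenerate points exhibited.

These results leave open *partial regularity*: is the geodesic smooth, or at least $C^2$, outside a closed set that is null or nowhere dense? Chen–Tian [CT] proposed such a theory for the analogous problem over a disc, based on holomorphic discs. Ross–Witt Nyström [RW] showed that these discs can miss an open set. For geodesics, Chen–Feldman–Hu [CFH, Conjectures/Questions 1.1 and 1.4] ask two questions:

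- Are generic nearby potentials joined by a smooth geodesic?
- Are two generic potentials joined by a "nearly smooth" geodesic, whose Kähler forms they expect to be smooth almost everywhere?

### New results

We say that a function is *nowhere $C^k$* on $U$ if it is $C^k$ on no nonempty open subset of $U$.

**Theorem A.** Let $n\ge2$, $\varepsilon>0$ and $E=\mathbb C/\mathbb Z[i]$. There are a flat Kähler form $\omega$ on $X=E^n$, trigonometric polynomials $\varphi_0,\varphi_1\in\mathcal H$, and an open set $U\subset X\times(0,1)$ with the following properties. For every $t\in(0,1)$ the slice $U_t$ satisfies $\mathrm{vol}_t(U_t)>1-\varepsilon$, and on every nonempty open subset of $U_t$:

1. the density $\omega_t^n/\omega^n$ has essential infimum zero;
2. this density is not almost everywhere zero.

In particular, $\varphi_t$ is nowhere $C^2$ on $U_t$.

So $C^{1,1}$ is optimal even in the sense of partial regularity, and even for analytic data. The Kähler class in Theorem A is irrational, but large singular sets also occur in rational classes.

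**Corollary A′.** For every $\varepsilon>0$ there are a polarized threefold and endpoints in $\mathcal H$ such that, for each $t\in(0,1)$, the largest open set on which $\varphi_t$ is $C^2$ has $\mathrm{vol}_t<\varepsilon$.

A second mechanism works in every Kähler class, and generically.

**Theorem B.** Let $(X,\omega)$ be any compact Kähler surface, let $\varphi_0=0$, and let $\mathcal N\subset\mathcal H$ be any $C^\infty$ neighbourhood of $0$.

1. There is $\varphi_1\in\mathcal N$ such that $\varphi_t$ is nowhere $C^\infty$ on $X$ for every rational $t\in(0,1)$. Thus the singular support of $\varphi$ is all of $X\times[0,1]$.
2. For every $\varepsilon>0$ there are an open set $U\subset X$ with $\mathrm{vol}_0(U)>1-\varepsilon$ and a nonempty open set $\mathcal V\subset\mathcal N$ such that, for a residual set of $\varphi_1\in\mathcal V$, the function $\varphi_t$ is nowhere $C^\infty$ on $U$ for every rational $t\in(0,1)$.

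Both statements also hold on the Kähler product of such a surface with any compact Kähler manifold.

This answers both questions of Chen–Feldman–Hu negatively in every dimension $n\ge2$. (Since $\omega$ is arbitrary, the Kuratowski–Ulam theorem gives the negative answer for generic *pairs* on surfaces. For products, see the remark in §5.3.)

**Theorem C.** In every Kähler class on every compact Kähler manifold of dimension at least two, there are endpoints in $\mathcal H$ whose geodesic has singular support with nonempty interior.

We make no claim in dimension one, and we do not know whether the conclusion of Theorem A can be realized on every surface.

### Methods

For Theorem A, a Legendre transform turns the geodesic into a family of obstacle problems on $\mathbb C$. Such transforms, and their link with harmonic measure, are used in [DR, RW, XY]. The new point is that our obstacles are *quasi-periodic*. Components of the contact set then disappear at a dense set of parameters, and each disappearance creates a singularity throughout the non-contact set.

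For Theorems B and C, we arrange that the Hamiltonian flow of $\dot\varphi_1$ expands exponentially on an open set. A perturbation of the endpoint reaches the interior through an exponentially decaying Poisson kernel. The competition between these two exponentials allows only finitely many derivatives.

## 2. Tools

**(T1)** The geodesic is the largest *subgeodesic*, meaning an $\omega$-psh function independent of $s$ with boundary values at most $\varphi_0,\varphi_1$ (see [Da]). It is convex in $t$, and it is monotone and $1$-Lipschitz in the endpoints for the sup norm. It is $C^{1,1}$ on $X\times[0,1]$ by [CTW]. A $C^2$ path with $\omega_t>0$ is a subgeodesic exactly when $\ddot\varphi\ge|\partial\dot\varphi|^2_{\omega_t}$, and a geodesic exactly when equality holds.

**(T2) Kiselman's principle [Ki].** Suppose $u(z,w)$ is psh on $B\times\{\operatorname{Re}w\in C\}$, with $C$ open and convex, and is independent of $\operatorname{Im}w$. Then $\inf_w u$ is psh on $B$.

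**(T3)** The bounded closed form $\Omega=\omega+dd^c\varphi$ satisfies
$$\iota_{\partial_s}\Omega=-\tfrac12\,d\dot\varphi. \tag{2.1}$$
Contracting $\Omega^{n+1}=0$ with $\partial_s$ shows that $\chi(\dot\varphi)\Omega^n$ is closed for every smooth $\chi$. Hence the law of $\dot\varphi_t$ under $\mathrm{vol}_t$ is independent of $t\in[0,1]$, as observed by Berndtsson [Be]. Since $\dot\varphi_0\le\varphi_1-\varphi_0\le\dot\varphi_1$, for $a>0$ we get
$$\mathrm{vol}_t\{|\dot\varphi_t|\ge a\}\le(\mathrm{vol}_0+\mathrm{vol}_1)\{|\varphi_1-\varphi_0|\ge a\}. \tag{2.2}$$

**(T4) Sakai's theorem [Sa, Theorem 5.2].** Let $K\subset\mathbb C$ be closed and let $z_0$ be a non-isolated point of $\partial K$. Suppose that near $z_0$ there is a continuous function that is holomorphic off $K$ and equals $\bar z$ on $K$. Then, near $z_0$, one of the following holds:

- $K$ is one side of a regular analytic arc, or the region between two distinct tangent analytic arcs, or the thin side of an analytic cusp;
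- (*degenerate case*) $K$ is an infinite subset of a regular analytic arc, accumulating at $z_0$.

**(T5) Small geodesics [CFH, main theorem with $k=13$].** If $\|\varphi_0\|_{C^{13}}+\|\varphi_1\|_{C^{13}}$ is small enough, then $\omega_t>0$ and
$$\|\varphi\|_{C^{12}(X\times[0,1])}\le C(\|\varphi_0\|_{C^{13}}+\|\varphi_1\|_{C^{13}}).$$

## 3. Proof of Theorem A

Geodesics pull back to Kähler products, so we may take $n=2$.

### 3.1. Reduction to an obstacle problem

Use coordinates $z=x+iy$ and $w=\theta+i\eta$ on $E\times E$. For $\alpha\in\mathbb R$ and $\Lambda>0$, put
$$\xi=\theta-\alpha x=\operatorname{Re}(w-\alpha z),\qquad \omega=dd^c\big(\tfrac14|z|^2+\tfrac\Lambda2\xi^2\big). \tag{3.1}$$
Functions on $X$ independent of $\eta$ correspond to functions of $(z,\xi)\in\mathbb C\times\mathbb R$ satisfying
$$F(z+i,\xi)=F(z,\xi+1)=F(z,\xi),\qquad F(z+1,\xi)=F(z,\xi+\alpha). \tag{3.2}$$
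We call such functions *periodic*. The Laplacian $\Delta$ acts in $z$, with the second variable fixed.

Let $\varphi_0,\varphi_1\in\mathcal H$ be real-analytic and independent of $\eta$. Their geodesic is then independent of $\eta$. Define
$$f_j(z,p)=\min_\xi\big[\varphi_j(z,\xi)+\tfrac\Lambda2(\xi-p)^2\big],\qquad j=0,1,$$
$$v(z,p,\tau)=\min_{\xi\in\mathbb R,\ 0\le t\le1}\big[\varphi_t(z,\xi)+\tfrac\Lambda2(\xi-p)^2-t\tau\big]. \tag{3.3}$$
These functions are periodic in $(z,p)$, and the bracket in (3.3) is convex in $(\xi,t)$. The minimum defining $f_j$ is nondegenerate, so $f_j$ is real-analytic. Also $1+\Delta f_j\ge c>0$, since this quantity is four times a Schur complement of the matrix of $\omega_j$.

For bounded continuous $a,b$ on $\mathbb C$, let $P(a,b)$ be the largest $g\le\min(a,b)$ such that $g+|z|^2/4$ is subharmonic. The operator $P$ is monotone and $1$-Lipschitz for the sup norm.

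**Lemma 3.1.** We have $v(\cdot,p,\tau)=P\big(f_0(\cdot,p),\,f_1(\cdot,p)-\tau\big)$. The function $v$ is Lipschitz in all variables and $C^{1,1}$ in $z$, and $v-\Lambda p^2/2$ is concave in $(p,\tau)$.

*Proof.* Call the envelope $P_{p,\tau}$. By (T2), $v\le P_{p,\tau}$. Conversely, consider
$$\sup_p\big[P_{p,\tau}(z)-\tfrac\Lambda2(\xi-p)^2\big]+t\tau .$$
This function is periodic and at most $(1-t)\varphi_0+t\varphi_1$. After adding the potential in (3.1), it is a supremum of psh functions. Its upper regularization is therefore a subgeodesic, so it lies below $\varphi_t$. This gives $P_{p,\tau}\le v$.

The Lipschitz and concavity properties follow from (3.3). By [CTW] and (3.3), $v$ is semiconcave in $z$. Together with $\Delta v\ge-1$, this bounds its Hessian in $z$. ∎

Introduce the gaps and contact sets
$$u_j=f_j-j\tau-v\ge0,\qquad K_j(p,\tau)=\{z:u_j=0\},\qquad K=K_0\cup K_1 .$$
By balayage, $\Delta v=-1$ off $K$. For fixed $p$, the set $K_0$ decreases with $\tau$ and $K_1$ increases with $\tau$.

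A point $(z,\xi,t)$ with $0<t<1$ has *dual parameters*
$$p=\xi+\Lambda^{-1}\partial_\xi\varphi_t,\qquad \tau=\dot\varphi_t .$$
They depend continuously on the point, and for these parameters $(\xi,t)$ is a minimizer in (3.3). Conversely, if $v(z,\cdot,\cdot)$ is differentiable at $(p,\tau)$, then the minimizer in (3.3) is unique and is given by
$$t=-\partial_\tau v,\qquad \xi=p-\Lambda^{-1}\partial_pv. \tag{3.4}$$

### 3.2. The endpoints

Fix open discs $D_0,D_1,D$ with disjoint closures inside the open unit square.

**Lemma 3.2.** Let $0<\varepsilon<1/2$. There are $L>0$ and smooth functions $F_0,F_1$ on $X$, independent of $\eta$, with the following property. Suppose $|\alpha|$ is sufficiently small, $\Lambda$ is sufficiently large, and $\varphi_j$ is real-analytic, independent of $\eta$ and sufficiently $C^2$-close to $F_j$. Then $\varphi_j\in\mathcal H$, and for $|\tau|\le2L$:

(a) $K_0(p,\tau)\subset(D_0\cup D)+\mathbb Z[i]$ and $K_1(p,\tau)\subset D_1+\mathbb Z[i]$, for all $p$;

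(b) $K_0(0,\tau)$ misses $\overline D$, and $K_0(\frac12,\tau)$ meets $D$;

(c) $\mathrm{vol}_j\{|\varphi_1-\varphi_0|\ge 3L/2\}<2\varepsilon$ for $j=0,1$.

*Proof.* **Step 1: two deep wells.** Let $G_j\le0$ solve $\Delta G_j=\delta_{a_j}-1$ on $E$, where $a_j$ is the centre of $D_j$. Choose $C$ with $G_j\ge-C$ off $D_j$. For large $L$, put
$$g_j=(1-\varepsilon)\max(G_j,-L)+\varepsilon\max(G_j,-2L/\varepsilon),\qquad v^0=P(g_0,g_1-\tau).$$
The envelope $v^0$ descends to $E$.

Let $-2L\le\tau\le0$. Then $v^0\le-L$ on $Q_0=\{G_0\le-L\}$, and $v^0\le-L/2$ on $Q_1=\{G_1\le-2L/\varepsilon\}$. With $\sigma=\varepsilon/8$, the function
$$(1-\sigma)G_0+\sigma G_1-\sigma L+C$$
is at least $-L$ on $\partial Q_0$ and at least $-L/2$ on $\partial Q_1$. Its Laplacian is $-1$ outside $Q_0\cup Q_1$, so it dominates $v^0$ there. Hence $v^0\le C-\sigma L$ everywhere.

Exchanging the indices when $\tau\geq 0$, we obtain $v^0\le\min(0,-\tau)+C-\sigma L$ for $|\tau|\le2L$. So for large $L$,
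$$g_j-j\tau-v^0>2\quad\text{on }E\setminus D_j .$$

The probability measure $1+\Delta g_j$ has mass $1-\varepsilon$ on the curve $\{G_j=-L\}$. This curve lies in the open set $O=\{|g_1-g_0|<5L/4\}\cap(D_0\cup D_1)$. Now smooth $g_j$ by the heat kernel for a short time, keeping the notation and the set $O$. Then $1+\Delta g_j>0$ and
$$g_j-j\tau-v^0>1\ \text{ off }D_j,\qquad \int_O(1+\Delta g_j)>1-2\varepsilon,\qquad \sup_O|g_1-g_0|<\tfrac{3L}2. \tag{3.5}$$

**Step 2: a well of variable depth.** Let $b$ be the centre of $D$. For any $M$ there is $W\in C_c^\infty(D)$ with $W\le0$, $W(b)\le-M$ and $1+\Delta g_0+\Delta W>0$. Indeed, take a small fixed multiple of a cutoff times $\log(|z-b|^2+\delta^2)$, with $\delta$ small.

Let $\chi:\mathbb R/\mathbb Z\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ near $\frac12$. Put
$$F_0=g_0(z)+\chi(\theta)W(z),\qquad F_1=g_1(z).$$
For small $|\alpha|$ we have $1+\Delta F_j\ge c>0$. For $\varphi_j$ close to $F_j$ and large $\Lambda$, it follows that $\omega_j>0$ and
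$$\omega_j^2/\omega^2=1+\Delta\varphi_j+O(\Lambda^{-1}),\qquad |f_j(z,p)-F_j(z,p)|<\tfrac14 .$$
Here $F_j$ is written in the coordinates $(z,\xi)$ and evaluated at $\xi=p$. With (3.5), this proves (c).

Since $F_j\le g_j$, we have $v\le v^0+\frac14$. So (3.5) gives (a). It also gives the first half of (b), because $F_0(z,0)=g_0(z)$ on $\overline D$ for small $|\alpha|$.

Finally, $v\ge F_0-\|g_1-g_0\|_\infty-2L-\frac14$, because the right side is a competitor for the envelope. Thus $v\ge-C'$ on $\partial D$, with $C'$ independent of $M$. If $K_0(\frac12,\tau)$ missed $D$, then $v$ would be superharmonic on $D$, and
$$-C'\le v(b,\tfrac12,\tau)\le f_0(b,\tfrac12)\le-M+\tfrac14 .$$
Choosing $M>C'+1$ excludes this. ∎

Fix such data, with $\varphi_j$ trigonometric polynomials and **$\alpha$ irrational**. Put $J=(-2L,2L)$ and $U=\{0<t<1,\ \dot\varphi\in J\}$. By (2.2), $\mathrm{vol}_t(U_t)>1-4\varepsilon$. As $\varepsilon$ is arbitrary, it remains to prove assertions 1 and 2 of the theorem.

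### 3.3. The contact set

**Lemma 3.3.** Fix $p\in\mathbb R$ and $\tau\in J$. Let $K'$ be the closure of the interior of $K$.

(a) The set $K'$ is nonempty, and $K\setminus K'$ consists of isolated points of $K$. The open set $\mathbb C\setminus K'$ is connected, and $\Delta v=-1$ on it.

(b) If $z$ is not an isolated point of $K$, then $v(z,\cdot,\cdot)$ is differentiable at $(p,\tau)$.

(c) The functions $h=-\partial_\tau v$ and $k=\partial_pv$ extend continuously to $\mathbb C$ and are harmonic off $K'$. Moreover $0\le h\le1$, and $h=j$ on $K'\cap K_j$.

*Proof.* (a) Each disc $D'$ occurring in Lemma 3.2(a) can meet only one of the contact sets, say $K_j$. On $D'$,
$$\Delta u_j=(1+\Delta f_j)\mathbf 1_{\{u_j>0\}}\quad\text{a.e.} \tag{3.6}$$
So $u_j$ is subharmonic there, and no component of $\mathbb C\setminus K$ is contained in $D'$. The complement of the union of the discs is connected, so $\mathbb C\setminus K$ is connected.

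We apply (T4), using a device from [HS]. Near a point of $\partial K_j$, write $f_j+|z|^2/4=Q(z,\bar z)$ with $Q$ holomorphic. Since $Q_{z\bar z}>0$, the implicit function theorem solves
$$Q_z(z,S(z))=\partial_z\big(v+|z|^2/4\big)$$
for $S(z)$. The right side is continuous, is holomorphic off $K$, and equals $Q_z(z,\bar z)$ on $K$. So $S$ satisfies the hypothesis of (T4).

Near a degenerate point, $K$ has zero area, so $u_j$ is real-analytic by (3.6). Its zero set is then the whole arc. Thus the degenerate points form a one-dimensional submanifold without boundary. By (T4) this submanifold is a closed set, and it lies in the discs. If nonempty, it contains a Jordan curve, contradicting the connectedness of $\mathbb C\setminus K$.

Hence every non-isolated point of $K$ is the endpoint of an arc in $\operatorname{int}K$. By (3.6), $\Delta v=-1$ off $K'$. Since $v$ is bounded, $K'\neq\emptyset$.

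(b), (c) Fix $\nu\in\mathbb R^2$, and let a superscript $\sigma$ denote evaluation at $(p,\tau)+\sigma\nu$. By Lemma 3.1,
$$d_\nu(z)=\lim_{\sigma\downarrow0}\,(v^\sigma-v^0)/\sigma$$
exists everywhere and is bounded. It is harmonic off $K$, because locally the difference quotients are harmonic for small $\sigma$.

On $D'$, (3.6) gives $\Delta(u_j^\sigma-u_j^0)\ge-C\sigma$ wherever $u_j^\sigma>u_j^0$, and symmetrically with the two functions exchanged. So $|u_j^\sigma-u_j^0|/\sigma+C|z|^2$ is subharmonic. Let $m$ be the upper regularization of $\lim|u_j^\sigma-u_j^0|/\sigma$. Then $m+C|z|^2$ is subharmonic too.

We claim that $m=0$ on $\operatorname{int}K$. If $B_r(z)\subset K$, then $u_j^\sigma\le C\sigma$ on $B_r(z)$. On the other hand, $u_j^\sigma(z)>0$ would force $\sup_{B_r(z)}u_j^\sigma\ge cr^2/4$, by the maximum principle for $u_j^\sigma-c|\cdot-z|^2/4$ on $\{u_j^\sigma>0\}\cap B_r(z)$. So $u_j^\sigma(z)=0$ for small $\sigma$, which proves the claim.

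An arc is non-thin at its endpoint [Ra, Theorem 3.8.3], so $m=0$ on $K'$. Since $m$ is upper semicontinuous, $d_\nu$ is continuous at each point of $K'\cap K_j$, and it equals $\partial_\nu(f_j-j\tau)$ there.

The isolated points of $K$ are removable singularities for the bounded harmonic function $d_\nu|_{\mathbb C\setminus K}$. A bounded harmonic function on $\mathbb C\setminus K'$ is determined by its boundary values on $\partial K'$ [Ra, Theorem 3.6.9]. Therefore $d_\nu(z)$ is linear in $\nu$ unless $z$ is isolated in $K$. A concave function with linear directional derivatives is differentiable, which gives (b) and (c). The bounds on $h$ follow from (3.4). ∎

The next lemma is where irrationality enters.

**Lemma 3.4.** For every $p$, the set of $\tau\in J$ for which $K_0(p,\tau)$ has an isolated point is dense in $J$.

*Proof.* Let $\xi_0(z,p)$ be the minimizer defining $f_0$. By convexity in (3.3), $z\in K_0(p,\tau)$ exactly when $\dot\varphi_0(z,\xi_0(z,p))\ge\tau$. The function
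$$T(p)=\max_{z\in\overline D}\dot\varphi_0(z,\xi_0(z,p))$$
is continuous and $1$-periodic. By Lemma 3.2(b), its range contains $J$. Since $\alpha$ is irrational, the values $T(p+l\alpha)$, $l\in\mathbb Z$, that lie in $J$ are dense in $J$.

Let $\tau=T(p+l\alpha)\in J$. By (3.2), $K_0(p,\tau')$ meets $D+l$ for $\tau'=\tau$, but not for $\tau'>\tau$. Letting $\tau'\downarrow\tau$ gives $\Delta v(\cdot,p,\tau)=-1$ on $D+l$. So $K$ has no interior there, and its points there are isolated by Lemma 3.3(a). ∎

Now fix $t\in(0,1)$. Call $(z,\xi)\in U_t$ *good* if $z\notin K(p,\tau)$, where $(p,\tau)$ are its dual parameters.

**Lemma 3.5.** Good points are dense in $U_t$.

*Proof.* We never have $z\in K'(p,\tau)$, since (3.4) would give $t=h(z)\in\{0,1\}$. So at a point that is not good, $z$ is isolated in $K(p,\tau)$.

Suppose this holds for all $z$ in a disc, with $\xi$ fixed. The continuous real function $p(z)$ on that disc has an uncountable level set. But for fixed $p$ and $j$, the sets $K_j(p,\tau)$ are nested, and only countably many points can be isolated in some member of a nested family. Indeed, a given disc with rational centre and radius can isolate at most one such point. This is a contradiction. ∎

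At a good point, $h(z)=t$ by (3.4). Since the boundary values of $h$ are $0$ or $1$, it is nonconstant on the connected set $\mathbb C\setminus K'$.

### 3.4. Proof of assertion 1

As $\omega_t\le C\omega$, it suffices to exclude that $\omega_t\ge c\,\omega$, with $c>0$, on an open subset of $U_t$. Suppose this holds near a good point $(z_0,\xi_0)$, with dual parameters $(p,\tau_0)$. Fix this $p$ and write $v_\tau=v(\cdot,p,\tau)$. Legendre duality in $t$ gives
$$\phi(z):=\min_\xi\big[\varphi_t(z,\xi)+\tfrac\Lambda2(\xi-p)^2\big]=\sup_{\tau\in\mathbb R}\,[v_\tau(z)+t\tau].$$
For $z$ near $z_0$ the minimizer is near $\xi_0$, by strict convexity. Applying (T2) locally to the potential of $\omega_t$ minus $c|z|^2/4$, we obtain
$$1+\Delta\phi\ge c\quad\text{on a disc }B\ni z_0. \tag{3.7}$$

Shrink $B$ so that $\overline B$ misses $K(p,\tau)$ for $\tau$ near $\tau_0$. The function $-\partial_\tau v_\tau$ takes values both above and below $t$ on $B$ when $\tau=\tau_0$. The same holds for nearby $\tau$, because the derivative of a differentiable concave function is continuous. By Lemma 3.4, we can choose such a $\tau$ for which $K_0(p,\tau)$ has an isolated point $z_*$, possibly very far from $B$.

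From now on, $h$, $K'$ and $u_0$ refer to this $\tau$. Then $h>0$ on $\mathbb C\setminus K'$, and there is $z_1\in B$ with $h(z_1)=t$ and $dh(z_1)\ne0$. For $\sigma\in\mathbb R$, put
$$R_\sigma=v_\tau+\sigma h-v_{\tau-\sigma}.$$
On $\mathbb C\setminus K'$ this function is superharmonic in $z$. By concavity it is nonnegative and convex in $\sigma$, with $R_0=0$.

Since $v_{\tau-\sigma}\le f_0$, we have
$$R_\sigma\ge\sigma h-u_0\ge\sigma h-C|z-z_*|^2 .$$
So for small $\sigma>0$, we have $R_\sigma\ge c'\sigma$ on the disc $|z-z_*|\le c'\sqrt\sigma$.

Take a smooth domain compactly contained in $\mathbb C\setminus K'$ that contains $z_*$ and $\overline B$. Its positive Green function with pole $z_*$ is at most $C\log(1/\sigma)$ on the boundary of that small disc. The minimum principle therefore gives, for small $\sigma>0$,
$$R_\sigma\ge\frac{c_1\sigma}{\log(1/\sigma)}\quad\text{on }B. \tag{3.8}$$

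Consider
$$\Psi=\phi-v_\tau-t\tau=\sup_\sigma\,[\sigma(h-t)-R_\sigma]\ge0 .$$
Let $z\in B$ be a point where $\delta=h(z)-t$ is small and positive. The terms with $\sigma\le0$ are nonpositive. So are those with $\sigma\ge e^{-c_1/\delta}$, by (3.8) and the monotonicity of $R_\sigma/\sigma$. Hence
$$0\le\Psi(z)\le\delta e^{-c_1/\delta}.$$

For small $r$, take a disc of radius $r$ in $\{h>t\}$ with $z_1$ on its boundary. On this disc $0\le\Psi\le e^{-c_2/r}$. But $\Delta\Psi\ge c$ by (3.7), so $\sup\Psi\ge cr^2/4$ there. This is impossible as $r\to0$. ∎

### 3.5. Proof of assertion 2

Suppose $\omega_t^2=0$ near a good point with dual parameters $(p,\tau)$. Near that point, the function
$$\Gamma=\varphi_t+\tfrac\Lambda2(\xi-p)^2-t\tau-v(z,p,\tau)\ge0$$
satisfies $dd^c\Gamma=\omega_t$. By (3.4), its zero set is exactly
$$\{h(z)-t=0,\quad \Lambda(\xi-p)+k(z)=0\}.$$
Moving slightly along this set, we may assume $dh\ne0$ at our point. The two defining functions are pluriharmonic, with independent $(1,0)$-differentials. They are therefore the real parts of holomorphic coordinates $\zeta_1,\zeta_2$ centred at the point.

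On a small sphere $|\zeta|=r$, the pluriharmonic function $q=r^2/2+\operatorname{Re}(\zeta_1^2+\zeta_2^2)$ is negative wherever $\Gamma=0$. So $\delta q\le\Gamma$ on the sphere for small $\delta>0$. Since $(dd^c\Gamma)^2=0$, the comparison principle gives $\delta r^2/2\le\Gamma(0)=0$, a contradiction. This proves Theorem A. ∎

## 4. Proof of Corollary A′

Take the data of Lemma 3.2 with $\alpha=0$ and $\Lambda$ an integer, and denote the form (3.1) by $\omega^0$. Put $\gamma=-\Lambda\,dd^c(x\theta)$. The classes of $2\omega^0$ and $2\gamma$ are integral. Hence there is a Hermitian line bundle $\mathcal L\to E^2$ such that $\rho=\frac1{4\pi}\log|\cdot|^2$ satisfies $dd^c\rho=\gamma$ off the zero section.

Let $\ell>0$ be small and rational, and put $b(\rho)=\frac{\ell}{4\pi}\log(1+e^{4\pi\rho})$. Then $\tilde\omega=\omega^0+dd^cb(\rho)$ extends to a Kähler form with rational class on $\mathbb P(\mathcal O\oplus\mathcal L)$. The pullbacks of $\varphi_0,\varphi_1$ are Kähler potentials. Let $\tilde\varphi$ be their geodesic, which is invariant under rotation of the fibres.

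As $\ell\to0$, the normalized endpoint volume forms push forward to forms converging to those on $E^2$. By Lemma 3.2(c) and (2.2), the set $\tilde U_t=\{|\partial_t\tilde\varphi_t|<3L/2\}$ has $\mathrm{vol}_t>1-4\varepsilon$.

For $0<\alpha<\ell$, put $b_\alpha=b-\alpha\rho-\min(b-\alpha\rho)$ and $\varphi_t^\alpha=\min_\rho(\tilde\varphi_t+b_\alpha)$. This is the geodesic from $\varphi_0$ to $\varphi_1$ for the form
$$\omega^0+\alpha\gamma=dd^c\big(\tfrac14(1-\Lambda\alpha^2)|z|^2+\tfrac\Lambda2(\theta-\alpha x)^2\big).$$
Indeed, it is a subgeodesic by (T2), and any subgeodesic $\phi$ for this form gives a subgeodesic $\phi-b_\alpha$ on the threefold. After dividing the form and the potentials by $1-\Lambda\alpha^2$, Section 3 applies for every irrational $\alpha\in(0,\ell)$, provided $\ell$ is small.

Suppose $\tilde\omega_t\ge c\,\tilde\omega$ on an open subset of $\tilde U_t$. There $\partial_\rho(\tilde\varphi_t+b)$ is continuous and strictly increasing in $\rho$, so it takes an irrational value $\alpha\in(0,\ell)$ at some point. By (T2), the form $\omega^0+\alpha\gamma+dd^c\varphi_t^\alpha$ has a positive lower bound near the projection of that point. At the projection, $|\dot\varphi_t^\alpha|=|\partial_t\tilde\varphi_t|<3L/2$. This contradicts §3.4.

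So $\tilde\omega_t^3$ vanishes on every open subset of $\tilde U_t$ on which $\tilde\varphi_t$ is $C^2$. Rescaling makes the class integral. ∎

## 5. Proofs of Theorems B and C

Let $\varphi^\psi$ denote the geodesic from $0$ to $\psi$. Let $\mathcal U\subset C^\infty(X)$ be a small $C^{13}$-ball about $0$ on which (T5) holds.

### 5.1. An instability criterion

For $\psi\in\mathcal U$, the kernel of $\Omega$ defines a foliation whose leaves are holomorphic graphs over the strip $0\le t\le1$ [Se, Do]. Let $\kappa_t:X\to X$ be its holonomy from $t$ to $1$, and let $\Theta^s$ be its holonomy from $1$ to $1+is$. By (2.1), $\Theta^s$ is the flow of the Hamiltonian field $Z$ defined by
$$\iota_Z\omega_1=\tfrac12\,dH,\qquad H=\dot\varphi_1 .$$
The fields generating these holonomies are smooth functions of the $2$-jet of $\varphi$, and they vanish where $d_X\dot\varphi=0$. The maps $\kappa_t$ are uniformly bi-Lipschitz. Shrinking $\mathcal U$, we may assume $|\nabla Z|\le1$.

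Let $\psi'=\psi+\chi\in\mathcal U$, and mark its holonomies with primes. The difference $\varphi^{\psi'}-\varphi^\psi$ is bounded. It is subharmonic on the leaves of $\varphi^\psi$ and superharmonic on those of $\varphi^{\psi'}$. Hence
$$\int_{\mathbb R} P_t(s)\,\chi(\Theta'^s\kappa'_tx)\,ds\ \le\ (\varphi_t^{\psi'}-\varphi_t^\psi)(x)\ \le\ \int_{\mathbb R} P_t(s)\,\chi(\Theta^s\kappa_tx)\,ds. \tag{5.1}$$
Here $P_t(s)=\frac{\sin\pi t}{2(\cosh\pi s+\cos\pi t)}$ is the Poisson kernel of the strip. For fixed $t\in(0,1)$ it is comparable to $e^{-\pi|s|}$.

Fix a smooth map $\Pi:X\to\mathbb R^q$. Say that $\psi$ *spreads* $(x_0,t)$ *at rate* $\lambda>0$ if there is $c>0$ such that, for all large $T$, the set
$$\Sigma_T=\{\Pi(\Theta^s\kappa_tx):\ \operatorname{dist}(x,x_0)\le e^{-\lambda T},\ 0\le s\le T\}$$
contains at least $cT^4$ points at mutual distances at least $T^{-2}$.

Fix also a smooth function $b:\mathbb R^q\to[0,1]$ that equals $1$ on $\{|y|\le1\}$ and is supported in $\{|y|<2\}$.

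**Lemma 5.1.** Suppose $\psi$ spreads $(x_0,t)$ at rate $\lambda$, and let $m\ge8/\lambda$ be an integer. There are $y_T\in\Sigma_T$ such that the functions
$$\chi_T=e^{-4T}\,b\big(T^2(\Pi-y_T)\big),$$
which tend to $0$ in $C^\infty$, satisfy
$$\|\varphi_t^{\psi+\chi_T}-\varphi_t^\psi\|_{W^{m,\infty}(B)}\to\infty$$
for every coordinate ball $B$ about $x_0$. The norm is allowed to be infinite.

*Proof.* Put $\rho=e^{-\lambda T}$. In coordinates centred at $x_0$, fix a finite set on which no nonzero polynomial of degree less than $m$ vanishes identically. Scale it by $\rho$ to obtain points $x_i$. By Taylor's theorem, for any function $\delta\in W^{m,\infty}(B)$,
$$\sup_{\operatorname{dist}(x,x_0)\le\rho}|\delta(x)|\le C\max_i|\delta(x_i)|+C\rho^m\|\delta\|_{W^{m,\infty}(B)}. \tag{5.2}$$

The curves $\Pi(\Theta^s\kappa_tx_i)$, $|s|\le m\lambda T$, have total length $O(T)$. Their $2T^{-2}$-neighbourhood therefore contains only $O(T^3)$ points of any $T^{-2}$-separated set. So some $y_T=\Pi(\Theta^{s_*}\kappa_tx_*)\in\Sigma_T$ lies outside this neighbourhood.

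Put $\delta=\varphi_t^{\psi+\chi_T}-\varphi_t^\psi\ge0$. The upper bound in (5.1) gives $\delta(x_i)\le C\rho^m$.

The two geodesics differ by at most $e^{-4T}$ and are bounded in $C^4$. By interpolation, they differ by $O(e^{-2T})$ in $C^2$. Gronwall's inequality then gives
$$\operatorname{dist}(\Theta'^{s_*}\kappa'_tx_*,\ \Theta^{s_*}\kappa_tx_*)\le Ce^{-T}.$$
Thus $\chi_T(\Theta'^s\kappa_t'x_*)=e^{-4T}$ for $|s-s_*|\le cT^{-2}$. The lower bound in (5.1) yields
$$\delta(x_*)\ge cT^{-2}e^{-(4+\pi)T}.$$
Since $\rho^m\le e^{-8T}$ and $4+\pi<8$, the lemma follows from (5.2). ∎

**Proposition 5.2.** Let $\mathcal G$ be an open subset of a Fréchet space, let $g\mapsto\psi_g\in\mathcal U$ be continuous on $\mathcal G$, and let $U\subset X$ be open. Assume:

- every $\psi_g$ spreads every $(x_0,t)\in U\times(0,1)$, at a rate independent of $g$;
- for large $T$, the perturbations $\psi_g+\chi_T$ of Lemma 5.1 have the form $\psi_{g_T}$, with $g_T\to g$.

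Then for a residual set of $g$, the function $\varphi_t^{\psi_g}$ is nowhere $C^\infty$ on $U$ for all rational $t\in(0,1)$.

*Proof.* Fix a rational $t$ and a ball $B$ from a countable base of $U$. Choose $m$ as in Lemma 5.1 for the centre of $B$. For $M\in\mathbb N$, the set
$$\{g:\|\varphi_t^{\psi_g}\|_{W^{m,\infty}(B)}\le M\}$$
is closed by (T1), and has empty interior by Lemma 5.1. Any $g$ outside these countably many sets has the required property. ∎

### 5.2. Anosov shells

By Givental [Gi], the closed nonorientable surface $\Sigma$ of Euler characteristic $-4$ has a Lagrangian embedding in $\mathbb R^4$. Give $\Sigma$ a hyperbolic metric, and let $r$ be the fibre norm on $T^*\Sigma$.

By the theorems of Weinstein and Darboux, together with scaling, every nonempty open subset of a symplectic four-manifold contains a copy of $\{r\le3\}$ on which $\omega$ is a constant multiple of the canonical form. We call the image $A$ of $\{1\le r\le2\}$ a *shell*. By scaling, every Darboux ball contains a shell that fills a fixed fraction of its volume.

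Suppose $N=A\times Y\subset X$ carries a product symplectic form, where $Y$ is a point, a compact manifold or a closed polydisc. Define $Z_0$ on $N$ by $\iota_{Z_0}\omega=\frac12dr$. Under $A\cong S^*\Sigma\times[1,2]$, its flow is the geodesic flow at constant speed, acting trivially on the other factors.

So, for a suitable smooth metric, there is a smooth invariant orthogonal splitting $TN=E^u\oplus E^{cs}$ with $Z_0\in E^{cs}$. The forward flow expands the line field $E^u$ by $e^{as}$, for some $a>0$, and does not expand $E^{cs}$.

We will always choose $\Pi$ so that on $N$ it is the projection to $A$ followed by an embedding.

**Lemma 5.3.** There is $\eta_0>0$ with the following property. Suppose $Z=\vartheta Z'$ on $\operatorname{int}N$, where $\vartheta>0$ is continuous and $\|Z'-Z_0\|_{C^1}\le\eta_0$. Suppose also that the forward orbits of a neighbourhood of $\kappa_tx_0$ stay in a compact set $Q\subset\operatorname{int}N$. Then $\psi$ spreads $(x_0,t)$ at rate $\frac a3\min_Q\vartheta$.

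*Proof.* A vector $V=V^u+V^{cs}$ transported by the flow of $Z'$ satisfies
$$\tfrac d{ds}|V^u|^2\ge2a|V^u|^2-C\eta_0|V|^2,\qquad \tfrac d{ds}|V^{cs}|^2\le C\eta_0|V|^2 .$$
For small $\eta_0$, the cone $\{|V^{cs}|\le|V^u|\}$ is therefore forward invariant, and its vectors grow by a factor at least $ce^{as/2}$.

Put $S=T\min_Q\vartheta$, and take a short arc starting at $\kappa_tx_0$ and tangent to the cone. The time $S-1$ map of $Z'$ sends an initial subarc of length $O(e^{-aS/2})$ onto a curve $\gamma$ of a small fixed length $c_0<1$, tangent to the cone. Parametrize $\gamma$ by arclength $\sigma$, and flow it by $Z'$ for times $s\in[0,c_0]$.

In a small chart, the $\sigma$-derivative of the resulting map is bounded, and its $E^u$-component has fixed sign and size at least $\frac12$. The $s$-derivative is close to a fixed nonzero vector $Z_0$, which has no $E^u$-component. So the projection of this map to $A$ is a bi-Lipschitz embedding of $[0,c_0]^2$, with constants independent of $T$.

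For large $T$, the preimage of the subarc under $\kappa_t$ lies within distance $e^{-aS/3}$ of $x_0$. Flowing by $Z'$ for time at most $S$ takes $Z$-time at most $T$. Hence $\Sigma_T$ contains a uniformly bi-Lipschitz square, and so contains $cT^4$ points that are $T^{-2}$-separated. ∎

### 5.3. Proof of Theorem B(2)

By repeated use of Vitali's covering theorem, finitely many disjoint shells $A_i$ cover more than $1-\varepsilon$ of the normalized volume. Choose an open set $U\Subset\bigcup\operatorname{int}A_i$ with the same property. Let $\Pi$ be an embedding of $X$, and let $\psi_*\in C^\infty(X)$ equal $r$ on each shell. For small $\delta>0$, put
$$\psi_g=\delta(\psi_*+g),\qquad g\in C^\infty(X),\quad\|g\|_{C^{13}}<\delta. \tag{5.3}$$

By (T5) and the geodesic equation, $\|\ddot\varphi_t\|_{C^2}=O(\delta^2)$. So $H/\delta=\psi_*+O(\delta)$ in $C^2$, and $Z/\delta=Z_0+O(\delta)$ in $C^1$ on each shell. Also $\kappa_t$ moves points by $O(\delta)$.

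Since $H$ is conserved, orbits starting near $\kappa_t(U)$ stay in a fixed compact subset of the open shells. Lemma 5.3 applies with $\vartheta=\delta$, and Proposition 5.2 gives the conclusion on the open set (5.3). This set contains $\delta\psi_*$, so it meets the interior of $\mathcal N$ for small $\delta$. Let $\mathcal V$ be the intersection.

On a product with $Y$, use $N=A_i\times Y$, and let $\Pi$ factor through the surface. The proof is unchanged. ∎

*Remark.* Since (T5) allows both endpoints to vary, the same proof applies to the pairs $(\varphi_0,\varphi_1)=(\delta g',\psi_g)$ with $\|g'\|_{C^{13}}<\delta$. So the conclusion holds generically in an open set of pairs, on products as well as on surfaces.

### 5.4. Localization and proof of Theorem C

**Lemma 5.4.** Let $\beta\ge0$ be smooth and let $C_1>0$. If $\delta$ is small, $\|\psi\|_{C^2}\le C_1\delta$ and $|d\psi|\le C_1\delta\beta$, then
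$$0\le t\psi-\varphi_t^\psi\le C\delta^2\beta^2 ,$$
with $C$ independent of $\delta$ and $\psi$.

*Proof.* The first inequality is convexity. For the second, put $\phi_t=t\psi-C\delta^2t(1-t)\beta^2$. For small $\delta$ we have $\omega+dd^c\phi_t\ge\omega/2$ and $|d\dot\phi_t|\le2C_1\delta\beta$, while $\ddot\phi_t=2C\delta^2\beta^2$. If $C$ is first chosen large in terms of $C_1$, then $\phi$ is a subgeodesic by (T1). ∎

*Proof of Theorem C.* Near a point, a Kähler form has a potential $|z|^2+O(|z|^3)$. Cutting off the remainder at a small scale, we may assume that $\omega$, in the given class, is Euclidean on a chart $B\times Y'$. Here $B\subset\mathbb C^2$ is a ball and $Y'\subset\mathbb C^{n-2}$ is a polydisc, both centred at $0$. The torus $\mathbb T=(S^1)^{n-2}$ acts on the second factor.

Take a shell $A\subset B\setminus\{0\}$ and a smaller closed polydisc $Y$, and put $N=A\times Y$. Choose $\mathbb T$-invariant cutoffs $\beta_1,\beta$, compactly supported in the chart, with $\beta_1=1$ near $N$ and $\beta=1$ on $\operatorname{supp}\beta_1$. Let $\mathcal F$ be the Fréchet space of $\mathbb T$-invariant smooth functions supported in $\operatorname{supp}\beta_1$. Use the family (5.3), with $\psi_*,g\in\mathcal F$ and $\psi_*=r$ on $N$.

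By Lemma 5.4, the geodesic vanishes off $\operatorname{supp}\beta$. Rotating it inside the chart gives a geodesic with the same endpoints, so it is $\mathbb T$-invariant by uniqueness. Its Hamiltonian flow therefore preserves the moment maps of $\omega_1$, which are $|z_j|^2+O(\delta)$ for $j\ge3$. It also preserves $H/\delta$, which is $r+O(\delta)$ on $N$.

Fix a nonempty open set $U\Subset\operatorname{int}N$. For small $\delta$, these conservation laws keep orbits starting near $\kappa_t(U)$ in a compact subset of $\operatorname{int}N$. Lemma 5.3 applies with $\vartheta=\delta$ and $\Pi=\beta_1\cdot(z_1,z_2)$. Since $0\notin A$, the functions $\chi_T$ belong to $\mathcal F$ for large $T$. By Proposition 5.2, for a residual set of $g$ the singular support contains $U\times[0,1]$. ∎

### 5.5. Proof of Theorem B(1)

It suffices to treat a surface, since the example pulls back to products. Let $\Pi$ be an embedding of $X$.

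**One shell.** On a shell $A$, put
$$D=(r-1)(2-r),\qquad \beta=e^{-1/D},\qquad h=\int_1^r\beta,\qquad h_*=\int_1^2\beta .$$
Extend $\beta$ by zero. Extend $h$ by $0$ on $\{r\le1\}$ and by $h_*$ elsewhere. Both extensions are smooth on $X$. Consider
$$\psi_g=\delta(h+\beta^2g),\qquad g\in C^\infty(X),\quad\|g\|_{C^{13}}<\delta .$$
By Lemma 5.4 and (T5), the function $R=\varphi^{\psi_g}-t\psi_g$ satisfies
$$|R|\le C\delta^2\beta^2,\qquad \|R\|_{C^{12}}\le C\delta .$$
In particular, off $A$ the geodesic is locally a constant multiple of $t$, and $\kappa_t$ is the identity there.

Around a point of $\operatorname{int}A\times[0,1]$, interpolate these two bounds on a box of side $(\delta\beta^2)^{1/12}$. This side is much smaller than $D^2$, so $\beta$ varies by a bounded factor on the box. We obtain $|\nabla^jR|\le C\delta^{7/4}\beta^{3/2}$ for $j\le3$. Hence
$$H/\delta=h+e,\qquad |e|+|\nabla e|+|\nabla^2e|\le C\delta^{3/4}\beta^{3/2}. \tag{5.4}$$

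The field $Z'=Z/(\delta\beta)$ satisfies $\iota_{Z'}\omega_1=\frac12(dr+\beta^{-1}de)$. Since $|\nabla\beta|\le C\beta D^{-2}$, (5.4) gives $\|Z'-Z_0\|_{C^1}\le C\delta^{3/4}$ on the whole open shell.

Both $h$ and $h_*-h$ are at least $cD^2\beta$. So for small $\delta$ we have $|e|\le\frac12\min(h,h_*-h)$. As $H$ is conserved, $h$ and $h_*-h$ change by at most a factor of $3$ along any orbit. Moreover, $\kappa_t$ is uniformly bi-Lipschitz and preserves $\operatorname{int}A$. Therefore, for each $x_0\in\operatorname{int}A$, orbits starting near $\kappa_tx_0$ stay in a compact subset of $\operatorname{int}A$ that is independent of $g$.

Lemma 5.3 now applies with $\vartheta=\delta\beta$. The functions $\chi_T$ are supported in a fixed compact subset of $\operatorname{int}A$, so $\chi_T/(\delta\beta^2)\to0$ in $C^\infty$. Proposition 5.2 thus gives endpoints $\psi$, arbitrarily small in $C^\infty$, with two properties:

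- $\varphi_t^\psi$ is nowhere $C^\infty$ on $\operatorname{int}A$ for every rational $t\in(0,1)$;
- off $A$, the geodesic is locally a constant multiple of $t$.

**Filling $X$.** Choose pairwise disjoint shells $A_1,A_2,\dots$ whose interiors have dense union. To do so, run through a countable base of open sets, and place a new shell in each member that misses the shells already chosen.

For each $A_i$, choose $\psi_i$ as above, so small that $\psi=\sum\psi_i$ converges in $C^\infty$ to an element of $\mathcal N$ and $\sum\|\psi_i\|_{C^{13}}$ is small. By (T5), $\varphi=\sum\varphi^{\psi_i}$ converges in $C^{12}$ and has $\omega_t>0$.

On the connected set $A_i$, the function $\varphi$ differs from $\varphi^{\psi_i}$ by a constant multiple of $t$. So $\varphi$ satisfies the geodesic equation on a dense set, and hence everywhere. By uniqueness, $\varphi=\varphi^\psi$.

For rational $t\in(0,1)$, the function $\varphi_t$ is nowhere $C^\infty$ on each $\operatorname{int}A_i$, and therefore nowhere $C^\infty$ on $X$. ∎
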